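\documentclass[reqno,twoside,11pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newcommand{\sym}{\mathrm{sym}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ii}{\mathrm{i}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[A dimension-independent exponent in the Nash--Kuiper theorem]
{A dimension-independent H\"older exponent\\ in the Nash--Kuiper theorem}
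\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in codimension one, and in every dimension $d$, strictly short immersions of a contractible domain are uniform limits of $\cC^{1,\alpha}$ isometric immersions for all $\alpha<1/5$. The best exponent known before was $1/(2d-1)$. We reach the exponent $1/3$ for $d=3$ in codimension one and for every $d$ in codimension $k\geq d/2$, and the exponent $1/2$ in codimension $k\geq d$. These values refer to $\cC^2$ source and ambient metrics. H\"older metrics and the Monge-Amp\`ere system are covered as well. The proof lowers the rank of the metric defect by purely tangential corrugations, many of which act at the same time.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the H\"older regularity up to which isometric immersions of a $d$-dimensional domain, in codimension $k$, remain flexible. For fixed $k$, all exponents obtained so far tend to zero as $d\to\infty$. The reason is that the components of the metric defect are removed one after another, through the few available normal directions. We show that this loss can be avoided, and that flexibility holds in $\cC^{1,\alpha}$ for all $\alpha<1/5$, whatever $d$ and $k$ are.

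\medskip

\noindent Our starting point is the theorem of Inauen and Lewicka \cite{IL}, which converts a stage construction for the von K\'arm\'an system into flexibility of isometric immersions. We supply new stage constructions, and thereby improve the exponents in \cite[Corollary 7.3]{IL}.

\subsection{The systems (\ref{II}) and (\ref{VK})}
Let $g$ and $\bar g$ be Riemannian metrics on the closures of bounded open sets $\omega\subset\R^d$ and $\mathcal U\subset\R^{d+k}$. A map $u:\bar\omega\to\mathcal U$ is an isometric immersion if:
\begin{equation}\tag{II}\label{II}
(\nabla u)^T(\bar g\circ u)\nabla u=g\quad\mbox{in }\bar\omega.
\end{equation}
An immersion is \emph{strictly short} if the left hand side is smaller than $g$, as a quadratic form, at each point of $\bar\omega$. The small slope counterpart of (\ref{II}) is the von K\'arm\'an system:
\begin{equation}\tag{VK}\label{VK}
\frac12(\nabla v)^T\nabla v+\sym\nabla w=A\quad\mbox{in }\bar\omega,
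\end{equation}
for $v:\bar\omega\to\R^k$ and $w:\bar\omega\to\R^d$. It is also the weak form of the Monge-Amp\`ere system \cite{Lconv}.

\subsection{Main results}
For $d\geq2$ and $k\geq1$, set:
\begin{equation}\label{alpha0}
\alpha_0(d,k)=\left\{\begin{array}{ll}
\dfrac{d+k-1}{5d-k+1} & \mbox{if } 2k<d \mbox{ and } (d,k)\neq(3,1),\\[3mm]
1/3 & \mbox{if } k<d\leq 2k \mbox{ or } (d,k)=(3,1),\\[1mm]
1/2 & \mbox{if } d\leq k.
\end{array}\right.
\end{equation}
In particular, $\alpha_0(d,k)\geq 1/5$ in all cases.

\begin{theorem}\label{th_II}
Let $\omega\subset\R^d$ be a bounded, contractible open set with smooth boundary, and let $\mathcal U\subset\R^{d+k}$ be bounded and open. Let $g\in\cC^{r,\beta}(\bar\omega)$ and $\bar g\in\cC^{\bar r,\bar\beta}(\bar{\mathcal U})$ be Riemannian metrics, and let:
$$0<\alpha<\min\Big\{\alpha_0(d,k),\,\frac{r+\beta}{2},\,\frac{\bar r+\bar\beta}{2}\Big\}.$$
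Then every strictly short immersion $u\in\cC^1(\bar\omega,\mathcal U)$ is a uniform limit of solutions to (\ref{II}) of class $\cC^{1,\alpha}(\bar\omega,\mathcal U)$.
\end{theorem}

\begin{theorem}\label{th_VK}
Let $\omega\subset\R^d$ be a bounded open set with smooth boundary. Let $A\in\cC^{r,\beta}(\bar\omega,\R^{d\times d}_\sym)$ with $r+\beta\leq2$, and let $0<\alpha<\min\{\alpha_0(d,k),(r+\beta)/2\}$. Then every pair $(v,w)\in\cC^1(\bar\omega,\R^k\times\R^d)$ with $\frac12(\nabla v)^T\nabla v+\sym\nabla w<A$ in $\bar\omega$ is a uniform limit of $\cC^{1,\alpha}$ solutions to (\ref{VK}).
\end{theorem}

\noindent For example, every $\cC^2$ metric on a closed $d$-dimensional ball has an isometric immersion into $\R^{d+1}$ of class $\cC^{1,\alpha}$, for each $\alpha<1/5$, and for each $\alpha<1/3$ when $d=3$.

\medskip

\noindent The proof has three ingredients. First, we write the defect as a sum of only $d$ squares $\zeta_a\otimes\zeta_a$ of one-forms, which need not be integrable. Proposition \ref{prop_wave} removes any such square by a single scalar corrugation $V$, built from wave packets.

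\medskip

\noindent Second, $V$ need not be placed in a normal direction. Up to a small error, a tangential displacement alone performs the replacement:
\begin{equation}\label{merge}
\zeta_a\otimes\zeta_a+\zeta_i\otimes\zeta_i\quad\longmapsto\quad(\zeta_a+\nabla V)\otimes(\zeta_a+\nabla V),
\end{equation}
where $V$ is the corrugation of $\zeta_i$. The form $\zeta_a$, which we call the \emph{carrier}, thus acts as an extra codimension. In this way the defect is passed along the chain $\zeta_d\to\ldots\to\zeta_1$, and only $\zeta_1$ uses the normal direction.

\medskip

\noindent Third, we measure errors and their derivatives in an anisotropic norm determined by the defect itself. Forms of very different sizes can then be corrugated simultaneously, and a new passage along the chain can begin every three steps, regardless of $d$. This period gives the exponent $1/(2\cdot3-1)$.

\medskip

\noindent We do not claim that (\ref{alpha0}) is optimal. The thresholds proposed for codimension one are $1/3$ and $1/2$, see \cite{Gromov, DI, In}. We reach the first of them for $d=3$, but not for $d\geq4$. Remark \ref{rem_limit} shows that reordering our steps cannot improve on $1/5$ in the limit $d\to\infty$.

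\subsection{Prior developments}
Flexibility in $\cC^1$ is the theorem of Nash \cite{Nash} and Kuiper \cite{Kuiper}. Its H\"older version was announced by Borisov \cite{Borisov} and proved by Conti, De Lellis and Sz\'ekelyhidi \cite{CDS}. The exponent in codimension one was then raised in \cite{DIS, CHI}, and most recently by Inauen \cite{In}. Higher codimension was studied in \cite{Kallen, CS, Zhao, Lfull, CHIL, LL}. The parallel theory of (\ref{VK}) began with \cite{LP} and was extended to all $d,k$ in \cite{Lconv}.

\medskip

\noindent Table \ref{tab} lists the relevant exponents, with $s_*=s(s+1)/2$. Its next to last line is \cite[Corollary 7.3]{IL}, which rests in part on a result announced there as forthcoming. Theorem \ref{th_II} improves on all earlier entries whenever $d\geq3$ and $1\leq k\leq d$, except that at $(d,k)=(3,2)$ it matches the value $1/3$.

\begin{table}[ht]
\centering
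\begin{tabular}{||c|c|c||c||}
\hline
dimension & codimension & exponent & reference\\ \hline
$d$ & $1$ & $1/(1+d^2+d)$ & \cite{CDS}\\ \hline
$2$ & $1$ & $1/5$ & \cite{DIS}\\ \hline
$d$ & $1$ & $1/(1+d^2-d)$ & \cite{CHI}\\ \hline
$d$ & $1$ & $1/(2d-1)$ & \cite{In}\\ \hline
$d$ & $d$ & $1/(d+2)$, $\;1/(d+1)$ & \cite{CS}, \cite{Zhao}\\ \hline
$d$ & $k$ & $1/(1+2d_*/k)$ & \cite{LL}\\ \hline
$d$ & $d_*-d+1$ & $1$ & \cite{Lfull, CHIL, IL}\\ \hline
$d$ & $(s-1)_*<k\leq s_*$ & $1/(2(d-s)+1)$ & \cite{IL}\\ \hline
$d$ & $k$ & $\alpha_0(d,k)\geq1/5$ & Theorem \ref{th_II}\\ \hline
\end{tabular}
\vspace{2mm}
\caption{Flexibility exponents for (\ref{II}) with $\cC^2$ metrics.}\label{tab}
\end{table}

\noindent Several of our tools have earlier sources. Integration by parts of oscillatory errors is due to Cao, Hirsch and Inauen \cite{CHI}, and it was combined with a triangular ordering of the defect in \cite{In}. Absorbing non-oscillatory errors into the amplitudes goes back to K\"all\'en \cite{Kallen}. The gain from keeping the corrugations in one normal direction parallel, used in Part 2, comes from the full flexibility results \cite{IL2, CHIL}. Freezing phases through a partition of unity in the space of values follows De Lellis and Sz\'ekelyhidi \cite{DS}. Our packets have the scaling of \cite{CF}, and our anisotropic estimates are modeled on H\"ormander's symbol classes \cite{Hor}.

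\subsection{Organization of the paper}
Section \ref{sec_stage} states the result of \cite{IL} on which we rely, and section \ref{sec_preli} contains elementary lemmas. Part 1 constructs the corrugation (section \ref{sec_wave}), applies it to many forms at once (section \ref{sec_move}), and arranges such moves into a stage (section \ref{sec_schedule}). This already gives $1/5$ for all $d,k$, and $1/3$ for $d\leq2k$. Part 2 treats the cases $k\geq d$ (section \ref{sec_half}) and $(d,k)=(3,1)$ (section \ref{sec_three}), and completes the proofs of the main theorems.

\section{The stage formulation}\label{sec_stage}

Let $H_0=\sum_{p\leq q}\eta_{pq}\otimes\eta_{pq}$, where $\eta_{pq}=\frac{e_p+e_q}{|e_p+e_q|}$, and let $r_0=r_0(d)\in(0,1)$ be the radius from \cite[Lemma 3.2]{IL}. We only need to know that $|H-H_0|<r_0$ implies $2H\geq H_0\geq\Id_d$. For integers $J,S\geq1$, the following property was introduced in \cite[section 2]{IL}:
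\begin{equation}\tag{STA0}\label{STA0}
\left[\quad\begin{minipage}{12.8cm}
There are $\delta_0\in(0,1)$, $\sigma_0>1$, $L\in\mathbb N$ and $C$, determined by $d,k,J,S$, with this property. Let $\omega\subset\R^d$ be a bounded smooth domain, and let $0<\delta\leq\delta_0$, $\lambda\geq\delta^{-1/2}$, $\sigma\geq\sigma_0$. Suppose that $A_0\in\cC^L(\bar\omega,\R^{d\times d}_\sym)$ and $b_0^{pq}=b_0^{qp}\in\cC^L(\bar\omega,\R^k)$, $p,q=1\ldots d$, obey:
$$\begin{aligned}
&\|A_0-\delta H_0\|_0\leq\tfrac{r_0}{2}\delta,\qquad\|\nabla^{(m)}A_0\|_0\leq\lambda^m\delta\quad(1\leq m\leq L),\\
&\|\nabla^{(m)}b_0^{pq}\|_0\leq\lambda^{m+1}\delta^{1/2}\quad(0\leq m\leq L).
\end{aligned}$$
Then some $\tilde v\in\cC^2(\bar\omega,\R^k)$, $\tilde w\in\cC^2(\bar\omega,\R^d)$ satisfy:
$$\begin{aligned}
&\lambda\|\tilde v\|_0+\|\nabla\tilde v\|_0\leq C\delta^{1/2},\qquad\lambda\|\tilde w\|_0+\|\nabla\tilde w\|_0\leq C\delta,\\
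&\|\nabla^2\tilde v\|_0\leq C\lambda\sigma^J\delta^{1/2},\qquad\|\nabla^2\tilde w\|_0\leq C\lambda\sigma^J\delta,\\
&\big\|A_0+[\langle b_0^{pq},\tilde v\rangle]_{pq}-\tfrac12(\nabla\tilde v)^T\nabla\tilde v-\sym\nabla\tilde w\big\|_0\leq C\delta\sigma^{-S}.
\end{aligned}$$
\end{minipage}\quad\right]
\end{equation}
The next theorem is the only external result that our proofs use.

\begin{theorem}[{\cite[Theorem 7.2 and Corollary 8.4]{IL}}]\label{th_IL}
If (\ref{STA0}) holds with $J,S$, then Theorems \ref{th_II} and \ref{th_VK} hold with $1/(1+2J/S)$ in place of $\alpha_0(d,k)$.
\end{theorem}

\noindent We remove $\delta$ and $\lambda$ by scaling. On the dilated domain $\lambda\omega$, which we again call $\omega$, define symmetric matrix fields $D,b^1,\ldots,b^k$ and new unknowns $v,w$ by:
$$D(\lambda x)=\frac{2A_0(x)}{\delta},\quad b^j(\lambda x)=\frac{[\langle b_0^{pq}(x),e_j\rangle]_{pq}}{\lambda\delta^{1/2}},\quad\tilde v(x)=\frac{\delta^{1/2}}{\lambda}v(\lambda x),\quad\tilde w(x)=\frac{\delta}{\lambda}w(\lambda x).$$
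The data then satisfy:
\begin{equation}\label{data}
D\geq\Id_d,\qquad\|D\|_L+\sum_{j=1}^k\|b^j\|_L\leq C(d,k,L).
\end{equation}
The field in the last line of (\ref{STA0}) becomes $\delta/2$ times the \emph{defect}:
$$\cD(v,w)=D+2\sum_{j=1}^kv^jb^j-(\nabla v)^T\nabla v-2\,\sym\nabla w.$$
To prove (\ref{STA0}), it therefore suffices to construct from (\ref{data}), for all large $\sigma$, fields $v,w$ with:
\begin{equation}\label{goal}
\|v\|_1+\|w\|_1\leq C,\qquad\|\nabla^2v\|_0+\|\nabla^2w\|_0\leq C\sigma^J,\qquad\|\cD(v,w)\|_0\leq C\sigma^{-S}.
\end{equation}

\subsection{Notation and conventions}
We regard $w$ and gradients of functions as one-forms, and matrix fields as covariant tensors with two slots. The field $\nabla^{(m)}F$ of Cartesian partial derivatives has $m$ more slots than $F$, and $\|\cdot\|_m$ is the $\cC^m(\bar\omega)$ norm. We write $\zeta^2=\zeta\otimes\zeta$ and $\zeta\odot\eta=\frac12(\zeta\otimes\eta+\eta\otimes\zeta)$.

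\medskip

\noindent A \emph{coframe} $\Xi=(\xi_1,\ldots,\xi_d)$ is a tuple of pointwise independent one-forms on $\bar\omega$, identified with the matrix field whose rows are $\xi_a$. We denote by $|F|_\Xi(x)$ the Euclidean norm of the coefficients of $F(x)$ in the basis $\Xi(x)$. For $h,\mu>0$ we write:
\begin{equation}\label{class}
F\in\cO_\Xi(h;\mu)\qquad\mbox{if}\qquad|\nabla^{(m)}F|_\Xi\leq Ch\mu^m\ \mbox{ in }\bar\omega,\quad m=0,1,\ldots
\end{equation}
We call $\Xi$ \emph{$\mu$-regular} if $\xi_a\in\cO_\Xi(1;\mu)$ for all $a$.

\medskip

\noindent Each stage below consists of a number of operations that depends only on $d,k,J,S$. Each operation is given by a smooth pointwise formula in $x$ and in boundedly many derivatives of its input. Accordingly, (\ref{class}) is required for $m$ up to an order that starts at $L$ and drops by a bounded amount in each operation. We fix $L$ so that this order stays at least $3$. The constants in a conclusion, and the meaning of ``$\epsilon$ small'', depend only on $d,k,L$ and on the constants in the hypotheses. They never depend on $\omega$, on $\epsilon$, or on the frequencies.

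\section{Preliminary results}\label{sec_preli}

We begin with the rules for the classes (\ref{class}), which will be used throughout.

\begin{lemma}\label{lem_calc}
\begin{itemize}
\item[(i)] If $F\in\cO_\Xi(h;\mu)$ and $F'\in\cO_\Xi(h';\mu)$, then $F\otimes F'\in\cO_\Xi(hh';\mu)$ and $\nabla F\in\cO_\Xi(h\mu;\mu)$.
\item[(ii)] Let $\Phi$ be smooth near a fixed compact set $K$, and let $f$ be a $K$-valued tuple of functions in $\cO_\Xi(1;\mu)$. Then $\Phi(f)\in\cO_\Xi(1;\mu)$. If moreover $f'-f\in\cO_\Xi(h;\mu)$ with $h\leq1$, and the segments $[f(x),f'(x)]$ lie in $K$, then $\Phi(f')-\Phi(f)\in\cO_\Xi(h;\mu)$.
\item[(iii)] If $\Theta$ is a coframe with $|\xi_a|_\Theta\leq\rho$ for all $a$, and $F$ has $q$ slots, then $|F|_\Theta\leq C\rho^q|F|_\Xi$.
\item[(iv)] Let $\Xi$ be $\mu$-regular. Then $F\in\cO_\Xi(h;\mu)$ if and only if its coefficients in $\Xi$ belong to $\cO_\Xi(h;\mu)$. If $P$ has entries in $\cO_\Xi(1;\mu)$ and $|\det P|\geq1/C$, then the coframe $P\Xi$ is $\mu$-regular and its norms are equivalent to those of $\Xi$.
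\end{itemize}
\end{lemma}
\begin{proof}
The norm $|\cdot|_\Xi$ is multiplicative on tensor products and invariant under permutations of slots. Hence (i) and the first part of (ii) follow from the Leibniz and chain rules. For the second part, write the difference as $\int_0^1\nabla\Phi(f+t(f'-f))\,dt\cdot(f'-f)$. Expanding $F$ in $\Xi$ gives (iii).

In (iv), bounds on the coefficients imply bounds on $F$ by (i). For the converse, fix $x_0$ and change variables linearly so that $\Xi(x_0)=\Id_d$. At $x_0$ the norm $|\cdot|_\Xi$ is then Euclidean, and the $m$-th derivatives of $\Xi$, hence also of $\Xi^{-1}$, are at most $C\mu^m$. The coefficients of $F$ are its contractions with columns of $\Xi^{-1}$, so the Leibniz rule applies. The last assertion follows from (i) and (iii).
\end{proof}

\noindent The next lemma lets us freeze a coframe with relative accuracy $\epsilon$, however eccentric the coframe is.

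\begin{lemma}\label{lem_cover}
There are $\epsilon_0>0$ and $N_0\in\mathbb N$, depending only on $d$, such that for each $\epsilon\in(0,\epsilon_0)$ there exist matrices $P_n\in GL(d)$, $n\in\mathbb N$, for which the sets:
$$\mathcal G_n(\tau)=\{P\in GL(d);\ |PP_n^{-1}-\Id_d|\leq\tau\epsilon\}$$
have the following properties. The sets $\mathcal G_n(2)$ cover $GL(d)$. The family $\{\mathcal G_n(3)\}_n$ is locally finite and splits into $N_0$ subfamilies of pairwise disjoint sets.
\end{lemma}
\begin{proof}
Give $GL(d)$ the right-invariant Riemannian metric which is Euclidean at $\Id_d$. Whenever one of the numbers $\mathrm{dist}(P,Q)$ and $|PQ^{-1}-\Id_d|$ is small, they agree up to a factor $2$. Let $\{P_n\}$ be a maximal $\epsilon$-separated set. Maximality gives the covering property, and separation gives local finiteness. If $\mathcal G_n(3)$ meets $\mathcal G_{n'}(3)$, then $\mathrm{dist}(P_n,P_{n'})\leq12\epsilon$. The balls of radius $\epsilon/2$ around the points $P_{n'}$ are disjoint and congruent. By comparing volumes, each $n$ has fewer than $N_0(d)$ such neighbours $n'$. A greedy colouring finishes the proof.
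\end{proof}

\noindent Finally, we record the two ways of using a corrugation. For a function $V$, a one-form $W$ and a symmetric tensor $B$, denote:
$$\mathcal Q(V,W;B)=(\nabla V)^2-2VB+2\,\sym\nabla W.$$

\begin{lemma}\label{lem_update}
The \emph{normal update} $v'=v+Ve_j$, $w'=w-V\nabla v^j+W$ gives:
$$\cD(v',w')=\cD(v,w)-\mathcal Q(V,W;b^j+\nabla^2v^j).$$
For any one-form $\theta$, the \emph{tangential update with carrier $\theta$}, namely $v'=v$, $w'=w-V\theta+W$, gives:
$$\cD(v',w')=\cD(v,w)-\theta^2+(\theta+\nabla V)^2-\mathcal Q(V,W;\sym\nabla\theta).$$
\end{lemma}
\begin{proof}
Expand, using $\sym\nabla(V\theta)=\theta\odot\nabla V+V\sym\nabla\theta$, with $\theta=\nabla v^j$ in the first case.
\end{proof}

\part{The dimension-independent exponent}

\section{Corrugating a non-integrable form}\label{sec_wave}

Fix $\epsilon\in(0,1)$ and $\nu>0$, and set $\lambda=\nu/\epsilon$. Let $\Xi$ be a coframe with:
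\begin{equation}\label{slow}
\nabla\xi_a\in\cO_\Xi(\epsilon\nu;\nu)\qquad\mbox{for } a=1\ldots d.
\end{equation}
In particular, $\Xi$ is $\nu$-regular. Let $\zeta$ be one of its forms, and let $X$ be the corresponding vector of the dual frame. A symmetric tensor $F$ is \emph{aligned with $\zeta$ at frequency $\mu$} if:
$$F=\varphi\,\zeta^2+\zeta\odot z+H\qquad\mbox{with}\quad\varphi\in\cO_\Xi(1;\mu),\quad z\in\cO_\Xi(\epsilon;\mu),\quad H\in\cO_\Xi(\epsilon^2;\mu).$$
Let $\Xi_\epsilon$ be the coframe obtained from $\Xi$ by multiplying every form except $\zeta$ by $\epsilon$. We write $F\in\cW(h)$ if the coefficients of $F$ in $\Xi$ belong to $\cO_{\Xi_\epsilon}(h;\lambda)$. These coefficients may oscillate at frequency $\lambda$, but only at frequency $\nu$ along $\ker\zeta$. By Lemma \ref{lem_calc}:
\begin{equation}\label{incl}
\cO_\Xi(h;\nu)\subset\cW(h)\subset\cO_\Xi(h;\lambda).
\end{equation}

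\begin{proposition}\label{prop_wave}
Assume (\ref{slow}). Let $f\in\cO_\Xi(1;\nu)$ satisfy $f\geq1/C$, and let $F$ be aligned with $\zeta$ at frequency $\nu$. If $\epsilon$ is small, then there exist a function $V$ and a one-form $W$ with:
\begin{equation}\label{wave}
\mathcal Q(V,W;\lambda F)=f^2\zeta^2+E,
\end{equation}
and such that:
\begin{itemize}
\item[(i)] $\lambda V\in\cW(1)$, and each of $\nabla V$, $\lambda W$ has the form $p\zeta+q$ with $p\in\cW(1)$, $q\in\cW(\epsilon)$,
\item[(ii)] $E\in\cW(\epsilon^2)$,
\item[(iii)] $\lambda^{-1}\nabla^2V$ is aligned with $\zeta$ at frequency $\lambda$,
\item[(iv)] $E(X,\cdot)\in\cW(\epsilon^3)$.
\end{itemize}
\end{proposition}

\noindent Properties (iii) and (iv) are needed only in Part 2.

\begin{proof}
We may assume that $\zeta=\xi_1$. Abbreviate $\cO(h)=\cO_\Xi(h;\nu)$ and note that $\lambda^{-1}\nabla$ maps $\cO(h)$ into $\cO(\epsilon h)$. For a symmetric tensor $H$, put $\ell(H)=2H(X,\cdot)-H(X,X)\zeta$. The map $\ell$ preserves each class $\cO(h)$, and:
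\begin{equation}\label{ell}
\big(H-\zeta\odot\ell(H)\big)(X,\cdot)=0.
\end{equation}

\smallskip

{\bf 1. (Freezing the coframe)} Take $P_n$ from Lemma \ref{lem_cover}, denote its rows by $P_{n,l}$, and set:
$$\omega_n=\{x\in\bar\omega;\ \Xi(x)\in\mathcal G_n(3)\},\qquad Z_n=\epsilon^{-1}(\Xi P_n^{-1}-\Id_d).$$
Only finitely many $\omega_n$ are nonempty. On $\omega_n$, the constant columns of $P_n^{-1}$ have bounded components in the frame dual to $\Xi$, since these components are the entries of $\Xi P_n^{-1}$. By (\ref{slow}), the entries of $Z_n$ therefore obey the estimates of $\cO(1)$ on $\omega_n$. We also have $|P_{n,l}|_\Xi\leq C$ there. Fix a smooth cut-off $\phi$, equal to $1$ on $\{|Z|\leq2\}$ and supported in $\{|Z|<3\}$. The functions:
$$\chi_n=\phi(Z_n)\Big(\sum_{n'}\phi(Z_{n'})^2\Big)^{-1/2}$$
belong to $\cO(1)$, are supported in $\omega_n$, and satisfy $\sum_n\chi_n^2=1$.

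\smallskip

{\bf 2. (The packets)} Let $y\in\cO(\epsilon^2)$ be a one-form, to be chosen in step 3. On $\omega_n$ we have:
$$\zeta+y=P_{n,1}+\epsilon\sum_{l=1}^d\gamma_{n,l}P_{n,l},\qquad\gamma_{n,l}=(Z_n)_{1l}+\epsilon^{-1}(yP_n^{-1})_l,$$
and $|\gamma_{n,l}|\leq4$ for small $\epsilon$. For each index $\iota=(n,l,\pm)$, define a constant covector and an amplitude:
$$\eta_\iota=P_{n,1}\pm8d\epsilon P_{n,l},\qquad\psi_\iota=f\chi_n\Big(\frac{1\pm\gamma_{n,l}/8}{2d}\Big)^{1/2}\in\cO(1).$$
By (\ref{slow}), the form $\eta_\iota-\zeta$ obeys the estimates of $\cO(\epsilon)$ on $\omega_n$. Direct summation gives $\sum\psi_\iota^2=f^2$ and $\sum\psi_\iota^2\eta_\iota=f^2(\zeta+y)$, whence:
\begin{equation}\label{moment}
\sum_\iota\psi_\iota^2\eta_\iota^2=f^2\zeta^2+2f^2\zeta\odot y+\sum_\iota\psi_\iota^2(\eta_\iota-\zeta)^2.
\end{equation}
By Lemma \ref{lem_cover}, there are integers $1\leq c_\iota\leq2dN_0$ such that $c_\iota\neq c_{\iota'}$ whenever $\iota\neq\iota'$ and the corresponding sets $\omega_n,\omega_{n'}$ intersect. Define:
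$$V=\sum_\iota\frac{\sqrt2\,\psi_\iota}{c_\iota\lambda}\sin\big(c_\iota\lambda\langle\eta_\iota,x\rangle\big).$$
Then:
\begin{equation}\label{gradV}
\nabla V=\sum_{\iota,\pm}e^{\pm\ii c_\iota\lambda\langle\eta_\iota,x\rangle}u_\iota^\pm,\qquad u_\iota^\pm=\frac1{\sqrt2}\Big(\psi_\iota\eta_\iota\mp\frac{\ii\nabla\psi_\iota}{c_\iota\lambda}\Big)\in\frac{\psi_\iota}{\sqrt2}\,\zeta+\cO(\epsilon).
\end{equation}
In every sum in this proof, each point lies in the supports of boundedly many terms.

\smallskip

{\bf 3. (The non-oscillatory part)} By (\ref{moment}), the products of $u_\iota^+$ with $u_\iota^-$ contribute to $(\nabla V)^2$ the tensor:
$$f^2\zeta^2+2f^2\zeta\odot y+\Gamma_y,\qquad\Gamma_y=\sum_\iota\Big(\psi_\iota^2(\eta_\iota-\zeta)^2+\frac{(\nabla\psi_\iota)^2}{c_\iota^2\lambda^2}\Big)\in\cO(\epsilon^2).$$
Let $\Gamma_0$ be this field computed with $y=0$, and choose $y=-\ell(\Gamma_0)/(2f^2)\in\cO(\epsilon^2)$. Passing from $0$ to $y$ leaves $\chi_n,\eta_\iota,c_\iota$ unchanged and changes each $\psi_\iota$ by an element of $\cO(\epsilon)$. Hence $\Gamma_y-\Gamma_0\in\cO(\epsilon^3)$, and the contribution above belongs to:
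\begin{equation}\label{nonosc}
f^2\zeta^2+\big(\Gamma_0-\zeta\odot\ell(\Gamma_0)\big)+\cO(\epsilon^3).
\end{equation}

\smallskip

{\bf 4. (The oscillatory part)} The rest of $(\nabla V)^2-2\lambda VF$ is a sum of terms $e^{\ii\lambda\langle\kappa,x\rangle}G$ of two types. In the first, $G=u_\iota^\pm\odot u_{\iota'}^\pm$ and $\kappa=\pm c_\iota\eta_\iota\pm c_{\iota'}\eta_{\iota'}$, where the two signs are independent, but equal if $\iota=\iota'$. In the second, $G$ is a bounded constant multiple of $\psi_\iota F$ and $\kappa=\pm c_\iota\eta_\iota$. In both cases $G$ is aligned with $\zeta$ at frequency $\nu$, with complex coefficients.

On the common support of the amplitudes involved, $\kappa-c\zeta$ obeys the estimates of $\cO(\epsilon)$, where $c=\pm c_\iota\pm c_{\iota'}$ or $c=\pm c_\iota$. If this support is nonempty, then $c$ is a bounded \emph{nonzero} integer, by the choice of the $c_\iota$. Substituting $\zeta=\kappa/c-(\kappa-c\zeta)/c$, we get:
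$$G=\varphi\,\kappa^2+\kappa\odot z+H,\qquad\varphi\in\cO(1),\quad z\in\cO(\epsilon),\quad H\in\cO(\epsilon^2),$$
with $\varphi,z,H$ vanishing outside that support. Define successively:
$$z_1=z-\frac{\nabla\varphi}{\ii\lambda}\in\cO(\epsilon),\qquad H_1=H-\frac{\sym\nabla z_1}{\ii\lambda}\in\cO(\epsilon^2),\qquad z_2=\frac{\ell(H_1)}{c}\in\cO(\epsilon^2),$$
and let $Y=(\ii\lambda)^{-1}e^{\ii\lambda\langle\kappa,x\rangle}(\varphi\kappa+z_1+z_2)$. Since $\kappa$ is constant, differentiation gives:
\begin{equation}\label{osc}
\begin{split}
e^{\ii\lambda\langle\kappa,x\rangle}G-\sym\nabla Y&=e^{\ii\lambda\langle\kappa,x\rangle}\Big(H_1-\kappa\odot z_2-\frac{\sym\nabla z_2}{\ii\lambda}\Big)\\
&\in e^{\ii\lambda\langle\kappa,x\rangle}\Big(H_1-\zeta\odot\ell(H_1)+\cO(\epsilon^3)\Big).
\end{split}
\end{equation}
We set $W=-\frac12\mathrm{Re}\sum Y$, summing over all oscillatory terms.

\smallskip

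{\bf 5. (Conclusion)} On the relevant supports $|\kappa|_{\Xi_\epsilon}\leq C$. Therefore, multiplication by $e^{\ii\lambda\langle\kappa,x\rangle}$ takes a field of class $\cO(h)$ supported there into $\cW(h)$. Now (i) follows from the formulas for $V$ and $Y$ and from (\ref{gradV}). Properties (ii) and (iv) follow from (\ref{nonosc}), (\ref{osc}) and (\ref{ell}). Finally, by (\ref{gradV}), the field $\lambda^{-1}\nabla^2V$ is a sum of exponentials multiplied by the tensors:
$$\pm\ii c_\iota\,\eta_\iota\odot u_\iota^\pm+\frac1{\sqrt2}\Big(\eta_\iota\odot\frac{\nabla\psi_\iota}{\lambda}\mp\frac{\ii\nabla^2\psi_\iota}{c_\iota\lambda^2}\Big).$$
These are aligned with $\zeta$ at frequency $\nu$, which proves (iii) in view of (\ref{incl}).
\end{proof}

\section{Simultaneous corrugation of many forms}\label{sec_move}

We now describe one \emph{move}, which shrinks several of the forms composing the defect by the factor $\epsilon$. A form which has just been shrunk must \emph{rest} during the following move, because the errors of that move are comparable to its square.

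\medskip

\noindent Let $\Xi$ be a coframe and let $R\subset\{1,\ldots,d\}$ be the set of resting indices. Define the coframe $\Theta$ by:
\begin{equation}\label{theta}
\theta_a=\epsilon\xi_a\quad\mbox{for } a\in R,\qquad\theta_a=\xi_a\quad\mbox{for } a\notin R.
\end{equation}
Let $\mu\geq1$ and let $\mathbf s=(s_1,\ldots,s_d)$ be nonnegative integers, which count how often each form has been shrunk. We say that $(v,w)$ is \emph{adapted} to $(\Xi,R,\mu,\mathbf s)$ if:
\begin{itemize}
\item[(A1)] $\Xi$ is $\mu$-regular, and the Euclidean norms obey $|\theta_a|\leq C\epsilon^{s_a}$,
\item[(A2)] $|\nabla v|\leq C$, and $b^j,\nabla^2v^j\in\cO_\Xi(\mu;\mu)$ for $j=1\ldots k$,
\item[(A3)] $\cD(v,w)=\sum_{a,l}M_{al}\,\theta_a\otimes\theta_l$, where $M_{al}\in\cO_\Xi(1;\mu)$ and $M\geq\Id_d/C$.
\end{itemize}
A move \emph{admissible} for $(R,\mathbf s)$ consists of a set $I\subset\{1,\ldots,d\}\setminus R$ and an injective map:
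$$\pi:I\to\{e_1,\ldots,e_k\}\sqcup\big(\{1,\ldots,d\}\setminus(I\cup R)\big),$$
such that $s_{\pi(i)}\leq s_i$ whenever $\pi(i)$ is an index. Thus each $i\in I$ is sent either to a normal direction, or to a carrier which has been shrunk no more often than $i$.

\begin{proposition}\label{prop_move}
Let $(v,w)$ be adapted to $(\Xi,R,\mu,\mathbf s)$, let $(I,\pi)$ be admissible, and let $\epsilon$ be small. Put $\mu'=\mu/\epsilon^2$, $\mathbf s'=\mathbf s+\mathbf 1_I$ and $\rho=\epsilon^{\min_as_a}$. Then there exist a coframe $\Xi'$ and a pair $(v',w')$ adapted to $(\Xi',I,\mu',\mathbf s')$, such that:
\begin{equation}\label{incr}
\|\nabla^{(m)}(v'-v)\|_0+\|\nabla^{(m)}(w'-w)\|_0\leq C(\mu')^{m-1}\rho^m\qquad\mbox{for } m=0,1,2.
\end{equation}
\end{proposition}
\begin{proof}
{\bf 1. (Parameters)} For a constant $\Lambda\geq1$, set:
$$\tilde\epsilon=\epsilon/\Lambda,\qquad\nu=\mu/\tilde\epsilon,\qquad\lambda=\mu/\tilde\epsilon^2=\Lambda^2\mu'.$$
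All constants are independent of $\Lambda$ until it is fixed at the end of step 5. Let $\cS$ denote the scalar functions of class $\cO_\Theta(1;\lambda)$. Since $|F|_\Theta\leq\epsilon^{-q}|F|_\Xi$ for tensors with $q$ slots, $\cS$ contains the scalar functions of class $\cO_\Xi(1;\mu)$. For the same reason:
$$|\nabla^{(m)}\theta_a|_\Theta\leq C\epsilon^{-m-1}\mu^m\leq C\lambda^m\qquad\mbox{for } m\geq1,$$
so $\Theta$ is $\lambda$-regular. Likewise, $\epsilon^{-m-2}\mu^{m+1}\leq\lambda^{m+1}$ for $m\geq0$, so that:
\begin{equation}\label{oldB}
b^j,\nabla^2v^j\in\cO_\Theta(\lambda;\lambda).
\end{equation}

\smallskip

{\bf 2. (Decomposition of the defect)} Order the indices so that those outside $R$ come first, with $s_a$ nondecreasing, and those in $R$ come last. Let $M=U^TU$ be the Cholesky factorization, with $U$ upper triangular in this order. Then $U_{al}\in\cO_\Xi(1;\mu)$ and $U_{aa}\geq1/C$, and:
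$$\cD(v,w)=\sum_a\zeta_a^2,\qquad\zeta_a=\sum_lU_{al}\theta_l\in\cO_\Xi(1;\mu).$$
For $a\notin R$, let $\zeta_a^\circ=\sum_{l\notin R}U_{al}\theta_l$. Only indices with $s_l\geq s_a$ contribute to this sum, so:
\begin{equation}\label{sizes}
|\zeta_a^\circ|\leq C\epsilon^{s_a}.
\end{equation}

\smallskip

{\bf 3. (The updates)} Fix $i\in I$. Let $B_i=b^j+\nabla^2v^j$ if $\pi(i)=e_j$, and $B_i=\sym\nabla\zeta_{\pi(i)}$ otherwise. In both cases $B_i\in\cO_\Xi(\mu;\mu)$, so $B_i/\lambda\in\cO_\Xi(\tilde\epsilon^2;\nu)$. Let $\Xi^i$ be $\Xi$ with $\xi_i$ replaced by $\zeta_i$. The transition matrix has determinant $U_{ii}$, so $\Xi^i$ is $\mu$-regular and its norms are equivalent to those of $\Xi$.

Since $\mu=\tilde\epsilon\nu$, Proposition \ref{prop_wave} applies to $\Xi^i$ and $\zeta_i$, with parameters $\tilde\epsilon,\nu$, with $f^2=1-\epsilon^2$, and with $F=B_i/\lambda$. It yields $V_i,W_i$ such that:
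$$\mathcal Q(V_i,W_i;B_i)=(1-\epsilon^2)\zeta_i^2+E_i.$$
The forms $\zeta_i$ and $\tilde\epsilon\xi_a$, which compose $\Xi^i_{\tilde\epsilon}$, have bounded $\Theta$-norms. By Lemma \ref{lem_calc} (iii), scalar functions of class $\cW(1)$ thus belong to $\cS$. Expanding in $\Xi$, we obtain:
\begin{equation}\label{expand}
\nabla V_i=p_i\zeta_i+\frac1\Lambda\sum_aq_{ia}\,\epsilon\xi_a,\qquad E_i=\frac1{\Lambda^2}\sum_{a,l}E_{ial}\,(\epsilon\xi_a)\otimes(\epsilon\xi_l),
\end{equation}
with $p_i,q_{ia},E_{ial}\in\cS$. As $\lambda V_i\in\cS$, and $\lambda W_i$ has the same form as $\nabla V_i$, we also get:
\begin{equation}\label{VW}
V_i,W_i\in\cO_\Theta(1/\lambda;\lambda).
\end{equation}
For each $i\in I$, perform with $V_i,W_i$ the normal update in the direction $\pi(i)$, or the tangential update with carrier $\zeta_{\pi(i)}$. No direction and no carrier is used twice. By Lemma \ref{lem_update}, the resulting pair $(v',w')$ satisfies:
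\begin{equation}\label{newdef}
\cD(v',w')=\sum_a\tilde\zeta_a^2-\sum_{i\in I}E_i,\qquad\tilde\zeta_a=\left\{\begin{array}{ll}\epsilon\zeta_a&\mbox{if } a\in I,\\ \zeta_a+\nabla V_i&\mbox{if } a=\pi(i),\\ \zeta_a&\mbox{otherwise.}\end{array}\right.
\end{equation}

\smallskip

{\bf 4. (The new coframe)} Define:
$$\xi_a'=\left\{\begin{array}{ll}\theta_a&\mbox{if } a\in R,\\ \zeta_a^\circ+p_i\zeta_i^\circ&\mbox{if } a=\pi(i),\\ \zeta_a^\circ&\mbox{otherwise,}\end{array}\right.$$
and let $\Theta'$ be associated with $(\Xi',I)$ as in (\ref{theta}). We have $\Xi'=P\Theta$, where $P$ has entries in $\cS$. No carrier lies in $I$, so the terms $p_i\zeta_i^\circ$ can be removed by row operations, and $\det P=\prod_{a\notin R}U_{aa}\geq1/C$. By Lemma \ref{lem_calc} (iv), $\Xi'$ is $\lambda$-regular and its norms are equivalent to those of $\Theta$. Moreover, (\ref{sizes}) and $s_{\pi(i)}\leq s_i$ give $|\xi_a'|\leq C\epsilon^{s_a}$, that is, $|\theta_a'|\leq C\epsilon^{s_a'}$.

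\smallskip

{\bf 5. (Positivity of the new defect)} We claim that every $\epsilon\xi_a$ is a combination of the forms $\theta_l'$ with coefficients in $\cS$. For $a\in R$ we have $\epsilon\xi_a=\theta_a'$, because $R\cap I=\emptyset$. This is where the rest is used. For $a\notin R$ we have $\epsilon\xi_a=\sum_l(P^{-1})_{al}\,\epsilon\xi_l'$, and $\epsilon\xi_l'$ equals $\theta_l'$ or $\epsilon\theta_l'$. The claim follows.

For $a\notin R$, the difference $\zeta_a-\zeta_a^\circ$ is a combination of the forms $\theta_l=\theta_l'$, $l\in R$. The same holds for $\zeta_a$ itself when $a\in R$. Hence, by (\ref{expand}) and the claim:
$$(\tilde\zeta_a)_a=\big(Q_0+\Lambda^{-1}Q_1\big)\Theta',\qquad Q_0=\begin{pmatrix}\Id&*\\0&[U_{al}]_{a,l\in R}\end{pmatrix}.$$
Here the blocks correspond to the complement of $R$ and to $R$, and $Q_0,Q_1$ have entries in $\cS$. In particular, $Q_0^{-1}$ is bounded. By (\ref{expand}), (\ref{newdef}) and the claim again, the matrix of $\cD(v',w')$ in $\Theta'$ is:
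$$M'=Q_0^TQ_0+\Lambda^{-1}M_1,$$
where $M_1$ has entries in $\cS$. We now fix $\Lambda$, depending only on the constants above, so that $M'\geq\Id_d/C$. Then $\lambda$ is a constant multiple of $\mu'$, and (A1), (A3) hold for the new data.

\smallskip

{\bf 6. (The increments)} We have $|\theta_a|\leq C\rho$ and $\rho\leq1$. By Lemma \ref{lem_calc} (iii), together with (\ref{VW}), (\ref{oldB}) and $|\nabla v|\leq C$, the Euclidean norms satisfy:
$$|\nabla^{(m)}V_i|+|\nabla^{(m)}W_i|\leq C\lambda^{m-1}\rho^m,\qquad|\nabla^{(m)}\zeta_a|+|\nabla^{(m+1)}v|\leq C(\lambda\rho)^m,$$
for $m=0,1,2$. The Leibniz rule now gives (\ref{incr}), and in particular $|\nabla v'|\leq C$. The rest of (A2) follows from (\ref{oldB}) and (\ref{VW}).
\end{proof}

\section{Scheduling the moves}\label{sec_schedule}

A \emph{schedule} of length $T$ is a sequence of moves $(I_t,\pi_t)$, $t=1\ldots T$, in which the $t$-th move is admissible for $(I_{t-1},\mathbf s^{t-1})$. Here $I_0=\emptyset$ and $\mathbf s^t=\sum_{\tau\leq t}\mathbf 1_{I_\tau}$. Empty moves are allowed. The \emph{depth} of the schedule is $\min_as_a^T$.

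\begin{corollary}\label{cor_schedule}
If there is a schedule of length $T$ and depth $S\geq1$, then (\ref{STA0}) holds with this $S$ and with $J=T-S+1$.
\end{corollary}
\begin{proof}
Let $\epsilon=\sigma^{-1/2}$. By (\ref{data}), the pair $(0,0)$ is adapted to $(\Id_d,\emptyset,1,\mathbf 0)$. Apply Proposition \ref{prop_move} $T$ times, which is possible for large $\sigma$. By (A1) and (A3), the final defect is at most $C\epsilon^{2S}=C\sigma^{-S}$. In the $t$-th move we have $\mu'=\sigma^t$. Also $\min_as_a^{t-1}\geq S-(T-t+1)$, since a move raises each counter by at most one. Hence $\mu'\rho^2\leq\sigma^{T-S+1}$, and summing (\ref{incr}) over $t$ gives (\ref{goal}).
\end{proof}

\begin{theorem}\label{th_chain}
Let $N\geq2$ be even. Then (\ref{STA0}) holds with $J=T-S+1$, where:
\begin{itemize}
\item[(i)] $T=2N$ and $S=N$, if $d\leq2k$,
\item[(ii)] $T=d(3N+d)$ and $S=(d+k-1)N$, if $d>2k$.
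\end{itemize}
\end{theorem}
\begin{proof}
{\bf 1. (The case $d\leq2k$)} Split $\{1,\ldots,d\}$ into two sets with at most $k$ elements each, and send them alternately to the normal directions.

\smallskip

{\bf 2. (One round when $d>2k$)} Suppose that no index is resting and that the counters have arbitrary values. Choose a set $K$ of $2(k-1)$ indices. List the remaining $n=d-2k+2$ indices as $a_1,\ldots,a_n$, so that $s_{a_1}\leq\ldots\leq s_{a_n}$. A \emph{round} consists of the following moves, numbered $t=1\ldots3N+d$:
\begin{itemize}
\item for $t\leq3N$, two fixed halves of $K$ are sent alternately to $e_2,\ldots,e_k$,
\item the index $a_l$ belongs to $I_t$ exactly when $t=3m+n-l+1$ for some $m=0\ldots N-1$. It is then sent to $a_{l-1}$ if $l\geq2$, and to $e_1$ if $l=1$.
\end{itemize}
Let us check admissibility. At time $t$, the indices $a_l$ which are carriers, which lie in $I_t$, and which lie in $I_{t-1}$ satisfy, respectively:
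$$l\equiv n-t,\qquad l\equiv n-t+1,\qquad l\equiv n-t+2\pmod 3.$$
So these three groups are disjoint, and $\pi_t$ is clearly injective. Before the time $3m+n-l+1$, each of $a_l$ and $a_{l-1}$ has been shrunk exactly $m$ times in this round. Thus $s_{a_{l-1}}\leq s_{a_l}$ holds when it is needed.

The round raises the counters by $3N/2$ on $K$ and by $N$ elsewhere. Its last move is empty, so no index is resting at its end.

\smallskip

{\bf 3. (The whole schedule)} Perform $d$ rounds, letting $K$ run through the $d$ cyclic shifts of a fixed set. Each index lies in $K$ in exactly $2(k-1)$ rounds. All counters therefore end at $dN+(k-1)N$, and Corollary \ref{cor_schedule} applies.
\end{proof}

\begin{remark}\label{rem_limit}
In any schedule, the $t$-th move needs at least $|I_t|-k$ carriers, so $2|I_t|+|I_{t-1}|\leq d+k$. Summing over $t$ gives $3dS\leq(d+k)(T+1)$. The exponent produced by Corollary \ref{cor_schedule} thus satisfies:
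$$\frac1{1+2J/S}=\frac{S}{2(T+1)-S}\leq\frac{d+k}{5d-k}.$$
For fixed $k$, this bound tends to $1/5$ as $d\to\infty$. It limits the present method and is not a rigidity statement.
\end{remark}

\part{Higher exponents from parallel corrugations}

\noindent In this part all coframes are bounded, with bounded inverses. Their norms are equivalent to the Euclidean one, and we write $\cO(h;\mu)$ without a subscript. The Cholesky factorization and (\ref{data}) give:
$$D=\sum_{a=1}^d\xi_a^2,\qquad\xi_a\in\cO(1;1).$$

\section{The exponent $1/2$ in codimension $k\geq d$}\label{sec_half}

Here each form has its own normal direction. We keep the defect nearly proportional to $D$, so that the Hessian of $v^a$ stays aligned with $\xi_a$.

\begin{theorem}\label{th_half}
If $k\geq d$, then (\ref{STA0}) holds with $J=N+3$ and $S=2N$, for every $N\geq1$.
\end{theorem}
\begin{proof}
{\bf 1. (Inductive assumptions)} Set $\epsilon=\sigma^{-2}$, $\delta_t=\epsilon^t$ and $\nu_t=\epsilon^{-t-1}$. The numbers $m_t=\delta_t^{1/2}\nu_{t+1}=\epsilon^{-2-t/2}$ increase with $t$. We construct pairs $(v_t,w_t)$, $t=0\ldots N$, such that:
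\begin{itemize}
\item[(a)] $\cD(v_t,w_t)=\delta_t(D+\mathcal E_t)$ with $\mathcal E_t\in\cO(\epsilon;\nu_t)$, and $\nabla v_t\in\cO(1;\nu_t)$,
\item[(b)] $F_{t,a}=(b^a+\nabla^2v_t^a)/m_t$ is aligned with $\xi_a$ at frequency $\nu_t$, for $a=1\ldots d$.
\end{itemize}
For $t=0$, the zero pair has these properties, because $m_0=\epsilon^{-2}$.

\smallskip

{\bf 2. (The inductive step)} By Lemma \ref{lem_calc} (ii), the Cholesky factorization gives:
$$(1-\epsilon)D+\mathcal E_t=\sum_a\zeta_a^2,\qquad\zeta_a-\xi_a\in\cO(\epsilon;\nu_t).$$
Since $\epsilon\nu_t\geq1$, the coframe $(\zeta_a)_a$ satisfies (\ref{slow}) with $\nu=\nu_t$. At frequencies not smaller than $\nu_t$, alignment with $\zeta_a$ is equivalent to alignment with $\xi_a$. For each $a$, apply Proposition \ref{prop_wave} to $\zeta_a$ with $f=1$, $F=F_{t,a}$ and $\lambda=\nu_{t+1}$, obtaining $V_a,W_a,E_a$. Perform the normal update in the direction $e_a$ with the pair $(\delta_t^{1/2}V_a,\delta_tW_a)$. We have:
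$$\mathcal Q(\delta_t^{1/2}V_a,\delta_tW_a;m_tF_{t,a})=\delta_t\,\mathcal Q(V_a,W_a;\nu_{t+1}F_{t,a})=\delta_t(\zeta_a^2+E_a).$$
Hence (a) holds at $t+1$, with $\mathcal E_{t+1}=-\epsilon^{-1}\sum_aE_a$. Property (b) follows from Proposition \ref{prop_wave} (iii), because:
$$F_{t+1,a}=\frac{m_t}{m_{t+1}}\Big(F_{t,a}+\frac{\nabla^2V_a}{\nu_{t+1}}\Big).$$

\smallskip

{\bf 3. (Final bounds)} The increments of $v$ and $w$ in this step belong to $\cO(\delta_t^{1/2}/\nu_{t+1};\nu_{t+1})$. They are thus bounded in $\cC^1$, and their second derivatives are at most $Cm_t\leq Cm_{N-1}=C\sigma^{N+3}$. As $\delta_N=\sigma^{-2N}$, the pair $(v_N,w_N)$ satisfies (\ref{goal}).
\end{proof}

\section{The exponent $1/3$ for $d=3$, $k=1$, and the main theorems}\label{sec_three}

We first remove $\xi_1^2$ through the normal direction and $\xi_2^2$ through the carrier $\xi_3$. This can be done to any accuracy at a fixed cost in second derivatives, as in the full flexibility result for $d=k=2$ in \cite{IL2}. One last corrugation then removes the carrier.

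\begin{theorem}\label{th_three}
If $d=3$ and $k=1$, then (\ref{STA0}) holds with $J=2N+6$ and $S=2N$, for every $N\geq1$.
\end{theorem}
\begin{proof}
Write $b=b^1$. Set $\epsilon=1/\sigma$, $\delta_t=\epsilon^{2t+2}$ and $\nu_t=\epsilon^{-t-6}$, so that $\delta_t^{1/2}\nu_{t+1}=\epsilon^{-6}$ for all $t$.

\smallskip

{\bf 1. (Completing the square)} Let $\bar\theta\in\cO(1;\mu)$ with $\mu\geq1$, and let $\delta$ be small. Suppose that a symmetric tensor $H$ has coefficients $H_{al}\in\cO(1;\mu)$ in the coframe $(\xi_1,\xi_2,\bar\theta)$. Then:
\begin{equation}\label{square}
\bar\theta^2+\delta H=\theta^2+\delta\sum_{a,l\leq2}G_{al}\,\xi_a\otimes\xi_l,\qquad\mbox{with}\quad\theta-\bar\theta,\ G_{al}-H_{al}\in\cO(\delta;\mu).
\end{equation}
Indeed, it suffices to take:
$$\theta=\frac{(1+\delta H_{33})\bar\theta+\delta H_{13}\xi_1+\delta H_{23}\xi_2}{(1+\delta H_{33})^{1/2}},\qquad G_{al}=H_{al}-\frac{\delta H_{a3}H_{l3}}{1+\delta H_{33}}.$$

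\smallskip

{\bf 2. (The first two corrugations)} Apply Proposition \ref{prop_wave} in the coframe $(\xi_1,\xi_2,\xi_3)$, with $\epsilon^2$ in place of $\epsilon$, and with $\nu=\epsilon^{-2}$, $\lambda=\epsilon^{-4}$, $f^2=1-\epsilon^2$. For $\zeta=\xi_1$, take $F=\epsilon^4b$ and perform the normal update. For $\zeta=\xi_2$, take $F=\epsilon^4\,\sym\nabla\xi_3$ and perform the tangential update with carrier $\xi_3$. The resulting pair $(v_0,w_0)$ satisfies:
$$\cD(v_0,w_0)\in\bar\theta^2+\delta_0\big(\xi_1^2+\xi_2^2+\cO(\epsilon^2;\epsilon^{-4})\big),\qquad\bar\theta\in\xi_3+p\,\xi_2+\cO(\epsilon^2;\epsilon^{-4}),$$
where $p\in\cO(1;\epsilon^{-4})$. Let $\theta_0$ be the form given by (\ref{square}). Then $\theta_0,\nabla v_0\in\cO(1;\epsilon^{-4})$ and $|\det(\xi_1,\xi_2,\theta_0)|\geq1/C$. Consequently, the following conditions hold at $t=0$:
\begin{itemize}
\item[(a)] $\cD(v_t,w_t)=\theta_t^2+\delta_t\sum_{a,l\leq2}G_{al}\,\xi_a\otimes\xi_l$, where $G_{al}\in\cO(1;\nu_t)$, $G_{12}\in\cO(\epsilon;\nu_t)$, $G\geq\frac12\Id_2$,
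\item[(b)] $\theta_t-\theta_0\in\cO(\epsilon;\nu_t)$, $\;\nabla\theta_t\in\cO(\epsilon^{-6};\nu_t)$ and $\nabla v_t\in\cO(1;\nu_t)$,
\item[(c)] $F_1=\epsilon^6(b+\nabla^2v_t)$ and $F_2=\epsilon^6\,\sym\nabla\theta_t$ are aligned at frequency $\nu_t$ with $\xi_1$ and $\xi_2$, respectively.
\end{itemize}
Alignment in (c) refers to the parameter $\epsilon$. It holds at $t=0$ because then $F_1,F_2\in\cO(\epsilon^2;\nu_0)$.

\smallskip

{\bf 3. (The inductive step)} Assume (a), (b), (c) at some $t<N$. Write:
$$\sum_{a,l\leq2}G_{al}\,\xi_a\otimes\xi_l=h_1\zeta_1^2+h_2\zeta_2^2,\qquad\zeta_1=\xi_1+\frac{G_{12}}{G_{11}}\xi_2,\quad\zeta_2=\xi_2,$$
where $h_1=G_{11}$ and $h_2=\det G/G_{11}$ are at least $1/2$. Since $\epsilon\nu_t\geq\epsilon^{-5}$, the coframe $(\zeta_1,\zeta_2,\theta_0)$ satisfies (\ref{slow}) with $\nu=\nu_t$. As before, alignment with $\zeta_a$ and with $\xi_a$ are equivalent.

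For $a=1,2$, apply Proposition \ref{prop_wave} in this coframe to $\zeta_a$, with $F=F_a$, $\lambda=\nu_{t+1}$ and $f^2=h_a-\Lambda\epsilon^2$. Here $\Lambda$ is a constant, and the bounds on the output $V_a,W_a,E_a$ do not depend on it as long as $\Lambda\epsilon^2\leq1/4$. Use the pair $(\delta_t^{1/2}V_a,\delta_tW_a)$ in the normal update for $a=1$, and in the tangential update with carrier $\theta_t$ for $a=2$. We obtain:
$$\cD(v_{t+1},w_{t+1})=\bar\theta^2+\delta_{t+1}H,\qquad\bar\theta=\theta_t+\delta_t^{1/2}\nabla V_2,\qquad H=\Lambda(\zeta_1^2+\zeta_2^2)-\frac{E_1+E_2}{\epsilon^2}.$$
Consider the matrix of $H$ in the coframe $(\zeta_1,\zeta_2,\theta_0)$. By Proposition \ref{prop_wave} (ii), we can fix $\Lambda$, independently of $\epsilon$, so that its upper $2\times2$ block is at least $\Id_2$. All its entries then lie in $\cO(1;\nu_{t+1})$. By Proposition \ref{prop_wave} (iv), applied to both $E_1$ and $E_2$, the entry $(1,2)$ lies in $\cO(\epsilon;\nu_{t+1})$.

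Since $\delta_t^{1/2}\leq\epsilon$, we have $\bar\theta-\theta_0\in\cO(\epsilon;\nu_{t+1})$. Passing to the coframe $(\xi_1,\xi_2,\bar\theta)$ therefore changes the entries of $H$ only by elements of $\cO(\epsilon;\nu_{t+1})$. For small $\epsilon$, formula (\ref{square}) now defines $\theta_{t+1}$ and gives (a) at $t+1$. Further, $\delta_{t+1}\nu_{t+1}=\epsilon^{t-3}\leq\epsilon^{-4}$, so that:
$$\epsilon^6\nabla^2(v_{t+1}-v_t)=\frac{\nabla^2V_1}{\nu_{t+1}},\qquad\epsilon^6\nabla(\theta_{t+1}-\theta_t)\in\frac{\nabla^2V_2}{\nu_{t+1}}+\cO(\epsilon^2;\nu_{t+1}).$$
Conditions (b) and (c) at $t+1$ follow from Proposition \ref{prop_wave} (i) and (iii).

\smallskip

{\bf 4. (Removing the carrier)} At $t=N$, the defect differs from $\theta_N^2$ by at most $C\epsilon^{2N+2}$. Since $\epsilon^{-6}=\epsilon^N\nu_N$, the coframe $(\theta_N,\xi_1,\xi_2)$ satisfies (\ref{slow}) with the parameters $\epsilon^N$ and $\nu_N$. Apply Proposition \ref{prop_wave} with these parameters, so that $\lambda=\epsilon^{-2N-6}$, taking:
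$$\zeta=\theta_N,\qquad f=1,\qquad F=\lambda^{-1}(b+\nabla^2v_N)\in\cO(\epsilon^{2N};\nu_N).$$
After the normal update, the defect is at most $C\epsilon^{2N}=C\sigma^{-S}$. In every update of this proof, the increments of $v$ and $w$ belong to $\cO(1/\lambda;\lambda)$, where $\lambda\in[1,\sigma^{2N+6}]$ is the frequency of that update. This proves (\ref{goal}).
\end{proof}

\medskip

\noindent{\bf Proof of Theorems \ref{th_II} and \ref{th_VK}.}
Let $N\to\infty$ in the stages constructed above. The number $1/(1+2J/S)$ tends to $1/2$ in Theorem \ref{th_half}, and to $1/3$ in Theorems \ref{th_three} and \ref{th_chain} (i). In Theorem \ref{th_chain} (ii) it equals:
$$\frac{S}{2T-S+2}=\frac{(d+k-1)N}{(5d-k+1)N+2d^2+2},$$
which tends to $(d+k-1)/(5d-k+1)$. Hence, for each $\alpha<\alpha_0(d,k)$, property (\ref{STA0}) holds with some $J,S$ such that $\alpha<1/(1+2J/S)$. Theorem \ref{th_IL} completes the proof. \qed

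\end{document}
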